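\documentclass[12pt]{amsart}
\usepackage{amsmath}
\usepackage{amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}
\newtheorem{theo}[prop]{Theorem}
\newtheorem{coro}[prop]{Corollary}

\theoremstyle{definition}
\newtheorem{ques}[prop]{Question}
\newtheorem{rema}[prop]{Remark}

\def\cA{{\mathcal A}}
\def\cT{{\mathcal T}}
\def\bA{{\mathbb A}}
\def\bC{{\mathbb C}}
\def\bG{{\mathbb G}}
\def\bP{{\mathbb P}}
\def\Br{\mathrm{Br}}
\def\rN{{\mathrm N}}

\title[Stably rational quartic double spaces]{Isogenies and stable rationality of quartic double spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct smooth stably rational double covers of $\bP^n$ branched along a quartic, in every even dimension $n\ge 4$, by comparing torsors over isogenous Ch\^atelet surfaces. It follows that stable rationality is not a deformation invariant of smooth quartic double fourfolds.
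\end{abstract}

\maketitle

\section{Introduction}

We work over a field $k$ of characteristic zero that contains a primitive cube root of unity $\omega$. We write $X\sim X'$ when $X$ and $X'$ are birational over the ground field. A variety $X$ of dimension $n$ is {\em stably rational} if
$$
X\times \bP^r\sim \bP^{n+r}
$$
for some $r$. A {\em quartic double space} of dimension $n$ is a hypersurface
$$
X=\{w^2=F\}\subset \bP(1,\ldots,1,2),
$$
where $F$ is a quartic form in $n+1$ variables. It is smooth precisely when the branch divisor $\{F=0\}\subset \bP^n$ is smooth.

Smooth quartic double spaces are the del Pezzo manifolds of degree two. Over $\bC$, and in dimensions $n\ge 3$, the following is known:
\begin{itemize}
\item del Pezzo manifolds of degree at least four are rational \cite{IP};
\item in degree three, there are smooth stably rational cubics of every dimension, by recent work of Tschinkel and Zhang \cite{TZ}, while a very general cubic threefold is not stably rational \cite{EGFS};
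\item in degree two, every smooth threefold is nonrational \cite{Voi88}, and a very general member is not stably rational for $n=3$ \cite{Voi15} and for $n=4$ \cite{HPT-double};
\item some {\em singular} quartic double spaces are rational, see, e.g., \cite{CPZ}.
\end{itemize}
These results leave open whether a {\em smooth} quartic double space of dimension $n\ge 3$ can be stably rational. We know of no example in the literature, in any dimension. We settle this problem for all even $n$.

\begin{theo}
\label{theo:main}
Let $m\ge 1$, and write $x=(x_1,\ldots,x_m)$, $y=(y_1,\ldots,y_m)$. Let $G(z_0,x,y)$ be a quartic form over $k$ that vanishes on the linear spaces $\{x=0\}$ and $\{z_0=y=0\}$. Let $X_G$ be the quartic double space of dimension $2m+2$ given by
\begin{equation}
\label{eqn:main}
w^2=(z_1z_2+9z_0^2)^2-4z_0(z_1^3+z_2^3)-4G(z_0,x,y).
\end{equation}
Then $X_G\times \bP^5$ is rational over $k$. For general such $G$, the variety $X_G$ is smooth.
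\end{theo}

\begin{coro}
\label{coro:main}
For every even $n\ge 4$, the complex quartic double space
$$
w^2=(z_1z_2+9z_0^2)^2-4z_0(z_1^3+z_2^3)+z_3^4+\cdots+z_n^4
$$
is smooth and stably rational. The family of smooth complex quartic double fourfolds contains both stably rational members and members that are not stably rational.
\end{coro}

Earlier smooth families in which stable rationality varies can be found in \cite{HPT-quadric}, \cite{HKT}, and \cite{TZ}. Our construction does not reach odd $n$, see Remark~\ref{rema:odd}. We do not address the rationality of $X_G$ itself; for recent irrationality theorems on Fano weighted complete intersection fourfolds, see \cite{CHL}.

The use of torsors under tori in this subject is due to Colliot-Th\'el\`ene and Sansuc \cite{CTS}, and to their work with Beauville and Swinnerton-Dyer \cite{BCTSSD}. The stably rational varieties of \cite{BCTSSD} and \cite{TZ} are fibered in surfaces that are stably rational over the function field of the base. We combine two different fibrations, passing from one to the other through the quotient $Y_G$ of $X_G$ by
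$$
\tau:(z_1,z_2)\mapsto (\omega z_1,\omega^2z_2).
$$
The two steps are:
\begin{itemize}
\item In the first fibration, the generic fibers of $X_G$ and $Y_G$ are birational to Ch\^atelet surfaces related by a $3$-isogeny. We show that such surfaces are stably birational to each other (Proposition~\ref{prop:isogeny}).
\item In the second fibration, the generic fiber of $Y_G$ is birational to one of the stably rational surfaces of \cite{BCTSSD} (Proposition~\ref{prop:sigma}).
\end{itemize}

The paper is arranged as follows. Section~\ref{sect:chat} recalls torsors over Ch\^atelet surfaces and derives a criterion for stable birationality. Section~\ref{sect:isog} verifies this criterion for a pair of isogenous cubic surfaces. Section~\ref{sect:sigma} treats the fibers of the second fibration. Theorem~\ref{theo:main} and Corollary~\ref{coro:main} are proved in Section~\ref{sect:double}.

\section{Ch\^atelet surfaces and their torsors}
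\label{sect:chat}

In Sections~\ref{sect:chat}--\ref{sect:sigma}, the ground field is an arbitrary extension $K$ of $k$. We write $a\equiv b$ when $a/b$ is a square.

\subsection{Quaternion algebras}
\label{sect:quat}

For $a,b\in K^\times$, let $(a,b)\in \Br(K)$ be the class of the associated quaternion algebra. We use the following standard facts, see \cite[Chapters 1, 6, and 7]{GS} and \cite[Sections 3.7 and 6.1]{CTSk}:
\begin{itemize}
\item The symbol $(a,b)$ is symmetric, bimultiplicative, and killed by $2$. It vanishes if and only if $b=\nu_1^2-a\nu_2^2$ for some $\nu_1,\nu_2\in K$.
\item The conic $A\nu_1^2+B\nu_2^2=C$, with $ABC\neq 0$, has class $(-AB,AC)$. Smooth projective conics with the same class are isomorphic.
\item If $a$ is a unit for a discrete valuation $v$, then the residue of $(a,b)$ at $v$ is the class of $a^{v(b)}$ in the residue field, modulo squares.
\item A quaternion class in $\Br(K(z_1,z_2))$ with trivial residue along every irreducible curve in $\bA^2_K$ comes from $\Br(K)$.
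\end{itemize}
Over a finite product of fields, these are applied to each factor.

\subsection{Ch\^atelet surfaces}

Fix a monic separable cubic $P\in K[s]$, with discriminant $d$. Put
$$
L:=K[\theta]=K[s]/(P), \qquad R(s):=\frac{P(s)}{s-\theta}\in L[s].
$$
The polynomial $R$ is monic and quadratic, with discriminant $d/R(\theta)^2$. Completing the square gives
\begin{equation}
\label{eqn:dR}
(d,R(s))=0.
\end{equation}

Let $a\in K^\times$, and let $\ell\in K[s]$ be of degree one and prime to $P$. The associated {\em Ch\^atelet surface} is
$$
V:\quad \nu_1^2-a\nu_2^2=\ell(s)P(s)\neq 0.
$$
It carries the class
$$
\beta:=(a,R(s))\in \Br(L\otimes_KK(V)).
$$

\subsection{Rationality of torsors}

We regard the \'etale algebras
$$
K[\sqrt a]=K[T]/(T^2-a), \qquad L[\sqrt a]=L[T]/(T^2-a)
$$
as affine spaces over $K$, of dimensions $2$ and $6$, and write
$$
\rN(t_1+t_2\sqrt a)=t_1^2-at_2^2.
$$
The next statement is a form of the rationality of torsors over Ch\^atelet surfaces, which is due to \cite{BCTSSD} and \cite{CTSSD}. We include a proof of the version that we need.

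\begin{prop}
\label{prop:torsor}
Suppose that $V$ has a $K$-point, with $s$-coordinate $s_0$. Then the fivefold
$$
\cT:=\{\rN(t)=R(s)R(s_0)\}\subset V\times L[\sqrt a]
$$
is rational over $K$.
\end{prop}

\begin{proof}
Put $\nu=\nu_1+\nu_2\sqrt a$, and let $\nu_0$ be its value at the given point. Set
$$
\rho:=\frac{s-s_0}{\ell(s)},\qquad \eta:=\frac{\ell(\theta)}{s_0-\theta}\in L^\times.
$$
Then $K(\rho)=K(s)$, and
$$
1+\rho\eta=\frac{\ell(s_0)(s-\theta)}{\ell(s)(s_0-\theta)}.
$$
Since $\rN(\nu)=\ell(s)(s-\theta)R(s)$ on $V$, we have
$$
R(s)R(s_0)=(1+\rho\eta)\cdot \rN\left(\frac{\nu\nu_0}{\ell(s_0)(s-\theta)}\right).
$$
After rescaling $t$, we see that $\cT$ is birational to the fiber product, over the $\rho$-line, of $V$ and
$$
U:=\{(\rho,t)\in \bA^1\times L[\sqrt a]^\times:\ \rN(t)=1+\rho\eta\}.
$$
Note that $U$ is geometrically irreducible, being a torsor under a torus over an open subset of $\bA^1$.

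Take the norm from $L$ to $K$ in the equation of $U$. This shows that
$$
\frac{\ell(s_0)^3P(s)}{\ell(s)^3P(s_0)}\equiv \ell(s)P(s)\cdot \rN(\nu_0)
$$
is a norm from $K(U)[\sqrt a]$, and hence so is $\ell(s)P(s)$. The conic defining $V$ thus has a point over $K(U)$, and
$$
\cT\sim U\times \bP^1.
$$

Now consider
$$
Z:=\{(t_0,t,r)\in K[\sqrt a]^\times\times L[\sqrt a]^\times\times \bA^1:\ \rN(t)=\rN(t_0)+r\eta\},
$$
with $\bG_m$ acting with weights $(1,1,2)$. The map
$$
(\rho,t,t_0)\mapsto (t_0,\,t_0t,\,\rho\rN(t_0))
$$
identifies $U\times K[\sqrt a]^\times$ with $Z$. Hence $Z$ is geometrically irreducible, and $Z/\bG_m\sim U\times \bP^1$. It remains to show that the $\bG_m$-equivariant map
$$
Z\to L[\sqrt a]=\bA^6,\qquad (t_0,t,r)\mapsto v:=t-t_0,
$$
is birational, since this gives $Z/\bG_m\sim \bP^5$.

Write $t_0=p+q\sqrt a$ and $v=v_1+v_2\sqrt a$. The equation of $Z$ becomes
$$
2p\,v_1-2aq\,v_2-r\eta=-\rN(v).
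$$
This is a system of three linear equations in $p,q,r$. It has a unique solution whenever $v_1,v_2,\eta$ form a basis of $L$. So it suffices to find one geometric point of $Z$ at which they do. Identify $L\otimes_K\bar K$ with $\bar K^3$ and take
$$
t_0=1,\qquad r=0,\qquad t=(-1,\ e_1+e_2\sqrt a,\ 1),
$$
where $e_1^2-ae_2^2=1$ and $e_2\neq 0$. Then
$$
v_1=(-2,\,e_1-1,\,0),\qquad v_2=(0,\,e_2,\,0),
$$
and the third coordinate of $\eta$ is nonzero because $\eta$ is invertible.
\end{proof}

This recovers the stable rationality theorem of \cite{BCTSSD}:

\begin{coro}
\label{coro:bctssd}
If $a\equiv d$ and $V(K)\neq \emptyset$, then $V\times \bP^3$ is rational over $K$.
\end{coro}

\begin{proof}
The generic fiber of $\cT\to V$ is the Weil restriction, from $L\otimes_KK(V)$ to $K(V)$, of a conic with class $(a,R(s)R(s_0))$. This class vanishes by \eqref{eqn:dR}, so $\cT\sim V\times \bP^3$.
\end{proof}

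\subsection{A criterion for stable birationality}

Consider a second Ch\^atelet surface with the same cubic $P$,
$$
V':\quad \nu_1^2-a'\nu_2^2=\ell'(s')P(s')\neq 0,
$$
and assume that $a'\equiv ad$. By \eqref{eqn:dR}, either constant may be used to write the classes on $V$ and $V'$:
\begin{equation}
\label{eqn:beta}
\beta=(a,R(s))=(a',R(s)),\qquad \beta'=(a',R(s'))=(a,R(s')).
\end{equation}

\begin{prop}
\label{prop:criterion}
Suppose that there are dominant rational maps
$$
\varphi:V'\dashrightarrow V,\qquad \psi:V\dashrightarrow V'
$$
over $K$, with $\varphi^*\beta=\beta'$ and $\psi^*\beta'=\beta$. Then
$$
V\times \bP^5\sim V'\times \bP^5.
$$
\end{prop}

\begin{proof}
We apply the usual double fibration argument to
$$
W:=\{\rN(t)=R(s)R(s')\}\subset V\times V'\times L[\sqrt a].
$$
The generic fiber of $W\to V\times V'$ is the Weil restriction of a conic over $L\otimes_KK(V\times V')$, with class $\beta+\beta'$. Its birational type depends only on this class.

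Let $E=K(V)$. The map $\psi$ defines an $E$-point of $V'$, whose coordinate $s'_0$ satisfies $(a',R(s_0'))=\beta$. Therefore
$$
\beta+\beta'=(a',R(s')R(s'_0)).
$$
It follows that the generic fiber of $W\to V$ is $E$-birational to the fivefold that Proposition~\ref{prop:torsor} attaches to $V'_E$ and this point. That fivefold is rational over $E$, so $W\sim V\times \bP^5$. Exchanging the roles of $V$ and $V'$, and using $\varphi$, we get $W\sim V'\times \bP^5$.
\end{proof}

\section{Isogenous cubic surfaces}
\label{sect:isog}

Let $h\in K[\lambda]$ be a polynomial of degree two. After a translation of $\lambda$ we may write
$$
h(\lambda)=c\lambda^2+\gamma.
$$
Throughout this section we assume that
\begin{equation}
\label{eqn:nondeg}
c\neq 0,\qquad \gamma\neq 0,\tfrac1{27}.
\end{equation}
The polynomial $h^*:=\frac1{27}-h$ then satisfies the same conditions.

\subsection{The isogeny}

Consider the affine cubic surfaces
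\begin{align*}
S_h&:\quad u_1u_2u_3=h(\lambda),\qquad u_1+u_2+u_3=1,\\
S'_h&:\quad z_1z_2-z_1^3-z_2^3=h(\lambda).
\end{align*}
They are fibered in plane cubics over the $\lambda$-line. The classical $3$-isogeny between these cubics gives a rational map
\begin{equation}
\label{eqn:phi}
\varphi_h:S'_h\dashrightarrow S_h,\qquad
(u_1,u_2,u_3)=\left(\frac{z_1^2}{z_2},\ \frac{z_2^2}{z_1},\ \frac{h(\lambda)}{z_1z_2}\right).
\end{equation}
Since $u_1u_2=z_1z_2$ and $u_1^2u_2=z_1^3$, this is birationally the quotient by $\tau$; in particular, it is dominant. There is also an isomorphism
$$
\iota_h:S'_h\stackrel{\sim}{\longrightarrow} S_{h^*},\qquad u_j=\tfrac13+\omega^jz_1+\omega^{-j}z_2,\quad j=1,2,3,
$$
because these three expressions have sum $1$ and product
$$
\tfrac1{27}+z_1^3+z_2^3-z_1z_2.
$$
We obtain a dominant map in the opposite direction:
$$
\psi_h:=\iota_h^{-1}\circ\varphi_{h^*}\circ\iota_{h^*}^{-1}:\ S_h\dashrightarrow S'_h.
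$$

\subsection{Conic bundle structures}

Put
$$
s:=u_1+u_2,\qquad s':=z_1+z_2,\qquad P(s):=s^3-s^2+4\gamma.
$$
The discriminant of $P$ is $d=16\gamma(1-27\gamma)$. By \eqref{eqn:nondeg}, $P$ is separable, and neither $1$ nor $-\frac13$ is a root. We keep the notation $L,\theta,R$ of Section~\ref{sect:chat}.

We will use two polynomial identities. If $H=u_1u_2(1-s)$, then
\begin{equation}
\label{eqn:id-u}
(1-s)(u_1-u_2)^2=4(\gamma-H)-P(s).
\end{equation}
If $H=z_1z_2-z_1^3-z_2^3=(1+3s')z_1z_2-s'^3$, then
\begin{equation}
\label{eqn:id-z}
(1+3s')(z_1-z_2)^2=4(\gamma-H)-P(s').
\end{equation}

By \eqref{eqn:id-u}, the generic fiber of $s:S_h\to \bA^1$ is the conic
$$
(1-s)(u_1-u_2)^2+4c\lambda^2=-P(s),
$$
with class $(-c(1-s),(s-1)P(s))$. The relation
$$
(s-1)P(s)=s^2(1-s)^2-4\gamma(1-s)
$$
shows that $(\gamma(1-s),(s-1)P(s))=0$. So the class of the conic equals $(-c\gamma,(s-1)P(s))$, and $S_h$ is birational over the $s$-line to
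$$
V:\quad \nu_1^2-a\nu_2^2=(s-1)P(s)\ne 0,\qquad a:=-c\gamma.
$$

The same applies to $S_{h^*}$, with the cubic $P^*(s)=s^3-s^2+4(\frac1{27}-\gamma)$. We have
\begin{equation}
\label{eqn:sym}
\iota_h^*(s)=\tfrac23-s',\qquad P^*(\tfrac23-s')=-P(s').
\end{equation}
Hence $S'_h$ is birational over the $s'$-line to
$$
V':\quad \nu_1^2-a'\nu_2^2=(s'+\tfrac13)P(s')\neq 0,\qquad a':=c(\tfrac1{27}-\gamma).
$$
Since $-3$ is a square in $K$,
$$
aa'=-\tfrac1{27}c^2\gamma(1-27\gamma)\equiv d.
$$
Thus $V$ and $V'$ are as in Proposition~\ref{prop:criterion}, and we may view $\beta$ and $\beta'$ as classes on $S_h$ and $S'_h$.

\subsection{Comparing Brauer classes}

\begin{prop}
\label{prop:brauer}
We have $\varphi_h^*\beta=\beta'$ and $\psi_h^*\beta'=\beta$.
\end{prop}

\begin{proof}
We begin with the first equality. It can be checked on each factor of $L$, so we let $L$ stand for one of these fields. In $L(z_1,z_2)$, put
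$$
H=z_1z_2-z_1^3-z_2^3,\qquad u_1=\frac{z_1^2}{z_2},\qquad u_2=\frac{z_2^2}{z_1},
$$
so that
$$
s=u_1+u_2=1-\frac{H}{z_1z_2}.
$$
Then $H=u_1u_2(1-s)$, and both \eqref{eqn:id-u} and \eqref{eqn:id-z} hold. On $S'_h$ we have $\gamma(\gamma-H)=a\lambda^2$. It therefore suffices to prove the vanishing of
$$
\cA:=\bigl(\gamma(\gamma-H),\ R(s)R(s')\bigr)\in \Br(L(z_1,z_2)).
$$
We compute its residue along an irreducible curve $D\subset \bA^2_L$. Note that every root $\sigma$ of $P$ satisfies
\begin{equation}
\label{eqn:root}
4\gamma=\sigma^2(1-\sigma).
\end{equation}

\smallskip
\noindent
{\em Case 1: $H=\gamma$ on $D$.}
Then $(1+3s')z_1z_2=s'^3+\gamma$ on $D$. The function $z_1z_2$ is nonconstant on each line $s'=\mathrm{const}$, so this equation can hold on such a line only if $s'=-\frac13$ and $\gamma=\frac1{27}$. This is excluded, so $s'$ is transcendental over $L$ in $L(D)$. In this field we have
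$$
z_1z_2=\frac{s'^3+\gamma}{1+3s'},\qquad s=\frac{s'^3-3\gamma s'}{s'^3+\gamma}.
$$
Using \eqref{eqn:root} we find, for every root $\sigma$ of $P$,
$$
s-\sigma=\frac{(1-\sigma)(s'-\sigma)(s'+\sigma/2)^2}{s'^3+\gamma}.
$$
The product over the two roots of $R$ is
$$
R(s)=R(1)\,R(s')\left(\frac{R(-2s')}{4(s'^3+\gamma)}\right)^2,
$$
and $R(1)=4\gamma/(1-\theta)=\theta^2$. Thus $R(s)R(s')$ is a unit along $D$ and restricts to a square. The residue of $\cA$ is trivial.

\smallskip
\noindent
{\em Case 2: $\gamma-H$ is a unit along $D$.}
The residue is trivial unless $R(s)$ or $R(s')$ has odd valuation. As $R$ has degree two, this can happen only when $s$, respectively $s'$, is regular along $D$ and restricts to a root $\sigma\in L(D)$ of $R$. We show that $\gamma(\gamma-H)$ is then a square in $L(D)$. By \eqref{eqn:root}, we have $\gamma\equiv 1-\sigma$ in this field.

If $s=\sigma$ on $D$, then \eqref{eqn:id-u} gives $\gamma-H\equiv 1-\sigma$, as required. If $s'=\sigma$ on $D$, then \eqref{eqn:id-z} gives
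$$
\gamma(\gamma-H)\equiv (1-\sigma)(1+3\sigma).
$$
The right side is the discriminant of
$$
\frac{P(T)}{T-\sigma}=T^2+(\sigma-1)T+\sigma^2-\sigma.
$$
This quadratic has the root $\theta\in L$, so its discriminant is a square in $L(D)$.

\smallskip
We conclude that $\cA$ comes from $\Br(L)$. Both $s$ and $s'$ have poles along the line at infinity. Since $R$ is monic of degree two, $R(s)$ and $R(s')$ are squares in the completion $L(z_1/z_2)((1/z_2))$. The group $\Br(L)$ injects into the Brauer group of this field, so $\cA=0$.

For the second equality, apply the first to $h^*$. By \eqref{eqn:sym}, the algebra attached to $P^*$ is identified with $L$ via $\theta^*=\frac23-\theta$, and the corresponding quadratic satisfies $R^*(\frac23-T)=R(T)$. We get
$$
\varphi_{h^*}^*(a',R^*(s))=(a',R^*(s')).
$$
Under $\iota_h$, the function $s$ on $S_{h^*}$ corresponds to $\frac23-s'$ on $S'_h$. Under $\iota_{h^*}$, the function $s'$ on $S'_{h^*}$ corresponds to $\frac23-s$ on $S_h$. Hence
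$$
\psi_h^*(a',R(s'))=(a',R(s)),
$$
which is the claim, by \eqref{eqn:beta}.
\end{proof}

Propositions~\ref{prop:criterion} and \ref{prop:brauer} yield:

\begin{prop}
\label{prop:isogeny}
If $h$ satisfies \eqref{eqn:nondeg}, then $S_h\times \bP^5\sim S'_h\times \bP^5$ over $K$.
\end{prop}

\section{A pencil of stably rational cubic surfaces}
\label{sect:sigma}

For $g\in K$, consider the affine cubic surface
$$
\Sigma_g:\quad u_1u_2u_3=\alpha^2-9\alpha+g,\qquad \alpha=u_1+u_2+u_3.
$$
The coefficient $9$, here and in \eqref{eqn:main}, is chosen so that Corollary~\ref{coro:bctssd} applies for all but two values of $g$.

\begin{prop}
\label{prop:sigma}
If $g\neq 27,\frac{81}4$, then $\Sigma_g\times \bP^3$ is rational over $K$.
\end{prop}

\begin{proof}
We use the coordinates $s=u_3$, $\nu_2=u_1-u_2$, and $\alpha$. Since $4u_1u_2=(\alpha-s)^2-\nu_2^2$, the equation reads
$$
(s-4)\alpha^2-2(s^2-18)\alpha+s^3-4g=s\nu_2^2.
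$$
Multiplying by $s-4$ and setting $\nu_1=(s-4)\alpha-s^2+18$, we obtain
\begin{equation}
\label{eqn:conic}
\nu_1^2-s(s-4)\nu_2^2=4P(s),
\end{equation}
where now
$$
P(s):=s^3-9s^2+gs+81-4g.
$$
Put $a:=81-4g$. The identities
\begin{align*}
s(s-4)&=s^2-s\cdot 2^2,\\
4sP(s)&=s^2(2s-9)^2-a\,s(s-4)
\end{align*}
show that $(s(s-4),s)=0$ and $(a\,s(s-4),sP(s))=0$. The class of the conic \eqref{eqn:conic} over $K(s)$ is therefore
$$
(s(s-4),P(s))=(s(s-4),sP(s))=(a,sP(s)).
$$
Hence $\Sigma_g$ is birational to
$$
V:\quad \nu_1^2-a\nu_2^2=sP(s)\neq 0.
$$

We have $P(0)=a\neq 0$, and
$$
P(s+3)=s^3-(27-g)s+(27-g).
$$
Thus the discriminant of $P$ is
$$
d=4(27-g)^3-27(27-g)^2=(27-g)^2a.
$$
So $V$ is a Ch\^atelet surface with $a\equiv d$. Since $P(4)=1$, it contains the point $(s,\nu_1,\nu_2)=(4,2,0)$, and Corollary~\ref{coro:bctssd} applies.
\end{proof}

\section{Quartic double spaces}
\label{sect:double}

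We now prove Theorem~\ref{theo:main}. The vanishing conditions on $G$ mean that
$$
G(1,x,y)=G_1(x,y)+G_2(x,y)+G_3(x,y),
$$
where $G_i$ is homogeneous of degree $i$ in $x$.

\subsection{Affine models}

In \eqref{eqn:main}, set $z_0=1$ and
$$
w=z_1z_2+9-2\alpha.
$$
This identifies a dense open subset of $X_G$ with the hypersurface
\begin{equation}
\label{eqn:X}
\alpha z_1z_2-z_1^3-z_2^3=\alpha^2-9\alpha+G(1,x,y).
\end{equation}
Let $Y_G$ be given by
\begin{equation}
\label{eqn:Y}
u_1u_2u_3=\alpha^2-9\alpha+G(1,x,y),\qquad \alpha=u_1+u_2+u_3.
\end{equation}
As in \eqref{eqn:phi}, this is a birational model of the quotient of $X_G$ by $\tau$.

\subsection{The first fibration}

Introduce new coordinates
$$
\lambda=\frac1\alpha,\qquad \xi_i=\frac{x_i}\alpha,\qquad \tilde z_i=\frac{z_i}{\alpha},\qquad \tilde u_j=\frac{u_j}\alpha,
$$
leaving $y$ unchanged. After division by $\alpha^3$, equations \eqref{eqn:X} and \eqref{eqn:Y} become
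$$
\tilde z_1\tilde z_2-\tilde z_1^3-\tilde z_2^3=h(\lambda)
$$
and
$$
\tilde u_1\tilde u_2\tilde u_3=h(\lambda),\qquad \tilde u_1+\tilde u_2+\tilde u_3=1,
$$
where
$$
h(\lambda)=\bigl(G_1(\xi,y)-9\bigr)\lambda^2+\bigl(G_2(\xi,y)+1\bigr)\lambda+G_3(\xi,y).
$$
So the generic fibers of the maps
$$
(\xi,y):X_G\dashrightarrow \bA^{2m},\qquad (\xi,y):Y_G\dashrightarrow \bA^{2m}
$$
are birational to $S'_h$ and $S_h$, over $K=k(\xi,y)$. Here
$$
c=G_1-9,\qquad \gamma=G_3-\frac{(G_2+1)^2}{4(G_1-9)}.
$$
At $\xi=0$ these take the values $-9$ and $\frac1{36}$, so \eqref{eqn:nondeg} holds in $K$. Proposition~\ref{prop:isogeny} gives
\begin{equation}
\label{eqn:XY}
X_G\times \bP^5\sim Y_G\times \bP^5.
\end{equation}

\subsection{The second fibration}

The generic fiber of
$$
(x,y):Y_G\to \bA^{2m}
$$
is the surface $\Sigma_g$ over $K=k(x,y)$, with $g=G(1,x,y)$. Since $g$ vanishes at $x=0$, it is different from $27$ and $\frac{81}4$. By Proposition~\ref{prop:sigma}, $\Sigma_g\times \bP^3$ is rational over $k(x,y)$. Hence $Y_G\times \bP^3$ is rational over $k$. Together with \eqref{eqn:XY}, this shows that $X_G\times \bP^5$ is rational over $k$.

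\subsection{Smoothness}

We first check that the plane quartic
$$
F_0:=(z_1z_2+9z_0^2)^2-4z_0(z_1^3+z_2^3)
$$
is smooth. It meets the line $z_0=0$ at $(0:1:0)$ and $(0:0:1)$, where $\partial F_0/\partial z_0=-4$. In the chart $z_0=1$, the critical points of $F_0$ are the solutions of
$$
(z_1z_2+9)z_2=6z_1^2,\qquad (z_1z_2+9)z_1=6z_2^2.
$$
If $z_1z_2=0$, then $z_1=z_2=0$ and $F_0=81$. Otherwise, multiplying the equations gives $(z_1z_2+9)^2=36z_1z_2$. Then $z_1z_2=9$, $z_1^3=z_2^3=27$, and $F_0=108$. No critical point lies on the curve.

A sum of smooth forms of the same degree in disjoint sets of variables is smooth, since its gradient vanishes only at the origin. Thus $X_G$ is smooth for
\begin{equation}
\label{eqn:G}
G=\sum_{i=1}^m x_iy_i(x_i^2+y_i^2).
\end{equation}
This form satisfies the hypotheses of Theorem~\ref{theo:main}. These hypotheses define a linear space of quartics, and smoothness is an open condition on it. This completes the proof of Theorem~\ref{theo:main}.

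\begin{proof}[Proof of Corollary~\ref{coro:main}]
Take $n=2m+2$ and $G$ as in \eqref{eqn:G}. Since
$$
8x_iy_i(x_i^2+y_i^2)=(x_i+y_i)^4-(x_i-y_i)^4,
$$
a linear change of the variables $x,y$ over $\bC$ takes $-4G$ to $z_3^4+\cdots+z_n^4$. This proves the first assertion. The second follows from the case $n=4$ and \cite[Theorem 1]{HPT-double}, which states that the double cover of $\bP^4_{\bC}$ branched along a very general quartic is not stably rational.
\end{proof}

\subsection{Odd dimensions}

\begin{rema}
\label{rema:odd}
The proof that $X_G\times\bP^5$ is rational does not require $x$ and $y$ to have the same number of entries. Smoothness does. If the numbers differ, the gradient of $G(0,x,y)$ vanishes at a nonzero geometric point of the larger of the spaces $\{x=0\}$ and $\{y=0\}$. Together with
$$
z_0=z_2=w=0,\qquad z_1^3=-\frac{\partial G}{\partial z_0}(0,x,y),
$$
this gives a singular point of $X_G$. Our examples of odd dimension are therefore all singular.
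\end{rema}

\begin{ques}
Is there a smooth stably rational quartic double space of odd dimension $n\ge 3$? In particular, can a smooth quartic double solid be stably rational?
\end{ques}

\begin{thebibliography}{BCTSSD85}

\bibitem[BCTSSD85]{BCTSSD}
A.~Beauville, J.-L. Colliot-Th\'el\`ene, J.-J. Sansuc, and P.~Swinnerton-Dyer.
Vari\'et\'es stablement rationnelles non rationnelles.
{\em Ann. of Math. (2)}, 121(2):283--318, 1985.

\bibitem[CHL26]{CHL}
J.~Cai, A.~Harder, and S.~Lee.
Irrational families of Fano weighted complete intersection fourfolds, 2026.
{\tt arXiv:2610.18489}.

\bibitem[CPZ25]{CPZ}
R.~Cheng, A.~Perry, and X.~Zhao.
Derived categories of quartic double fivefolds.
{\em Int. Math. Res. Not. IMRN}, 2025.

\bibitem[CTS87]{CTS}
J.-L. Colliot-Th\'el\`ene and J.-J. Sansuc.
La descente sur les vari\'et\'es rationnelles. II.
{\em Duke Math. J.}, 54(2):375--492, 1987.

\bibitem[CTSSD87]{CTSSD}
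J.-L. Colliot-Th\'el\`ene, J.-J. Sansuc, and P.~Swinnerton-Dyer.
Intersections of two quadrics and Ch\^atelet surfaces. I, II.
{\em J. Reine Angew. Math.}, 373:37--107 and 374:72--168, 1987.

\bibitem[CTSk21]{CTSk}
J.-L. Colliot-Th\'el\`ene and A.~N. Skorobogatov.
{\em The Brauer--Grothendieck group}.
Springer, Cham, 2021.

\bibitem[EGFS25]{EGFS}
P.~Engel, O.~de~Gaay~Fortman, and S.~Schreieder.
Matroids and the integral Hodge conjecture for abelian varieties, 2025.
{\tt arXiv:2507.15704}.

\bibitem[GS06]{GS}
P.~Gille and T.~Szamuely.
{\em Central simple algebras and Galois cohomology}.
Cambridge University Press, Cambridge, 2006.

\bibitem[HKT23]{HKT}
B.~Hassett, A.~Kresch, and Yu.~Tschinkel.
Stable rationality in smooth families of threefolds.
{\em Duke Math. J.}, 172(6):1145--1172, 2023.

\bibitem[HPT18]{HPT-quadric}
B.~Hassett, A.~Pirutka, and Yu.~Tschinkel.
Stable rationality of quadric surface bundles over surfaces.
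{\em Acta Math.}, 220(2):341--365, 2018.

\bibitem[HPT19]{HPT-double}
B.~Hassett, A.~Pirutka, and Yu.~Tschinkel.
A very general quartic double fourfold is not stably rational.
{\em Algebr. Geom.}, 6(1):64--75, 2019.

\bibitem[IP99]{IP}
V.~A. Iskovskikh and Yu.~G. Prokhorov.
{\em Fano varieties}, volume~47 of {\em Encyclopaedia Math. Sci.}
Springer, Berlin, 1999.

\bibitem[TZ26]{TZ}
Yu.~Tschinkel and Z.~Zhang.
Universal torsors over quartic del Pezzo surfaces and stable rationality, 2026.
{\tt arXiv:2608.20029}.

\bibitem[Voi88]{Voi88}
C.~Voisin.
Sur la jacobienne interm\'ediaire du double solide d'indice deux.
{\em Duke Math. J.}, 57(2):629--646, 1988.

\bibitem[Voi15]{Voi15}
C.~Voisin.
Unirational threefolds with no universal codimension 2 cycle.
{\em Invent. Math.}, 201(1):207--237, 2015.

\end{thebibliography}

\end{document}
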